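\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The exact norm of the Cauchy integral]
{The exact norm of the Cauchy integral on Lipschitz graphs and the Hele-Shaw flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the best constant in the Coifman--McIntosh--Meyer theorem. For every $M>0$, the supremum of the
$L^2$ norm of the Cauchy singular integral over all graphs of slope at most $M$ is given explicitly by an elliptic
integral. In particular, this supremum is asymptotic to $\sqrt{27\pi/8}\,M^{3/2}$ as $M \to \infty$.
The upper bound comes from a variational formula along the Hele-Shaw flow, and the lower bound from
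repeated insertion of fine oscillations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background on the Cauchy integral and its norm}
Let $A$ be a real-valued Lipschitz function on $\mathbb R$. Its graph $\Gamma$ is parametrized by
$\zeta(x)=x+iA(x)$ and has tangent angle $\theta_A=\arctan A'$. The {\it Cauchy singular integral} is
commonly written in two ways:
$$
S_\Gamma f(z)=\frac{1}{\pi i}\,{\rm p.v.}\!\int_\Gamma \frac{f(\zeta)}{\zeta-z}\,d\zeta, \qquad
C_A f(x)=\frac{1}{\pi i}\,{\rm p.v.}\!\int_{\mathbb R} \frac{f(y)}{\zeta(y)-\zeta(x)}\,dy.
$$
The first operator acts on $L^2(\Gamma)$ with respect to arc length, and the second acts on $L^2(\mathbb R)$. For $M>0$, we put
$$
N(M)=\sup_{\Vert A' \Vert_\infty \leq M} \Vert S_\Gamma \Vert, \qquad
\widetilde N(M)=\sup_{\Vert A' \Vert_\infty \leq M} \Vert C_A \Vert.
$$

Calder\'on \cite{Ca} proved that these quantities are finite for small $M$, and Coifman, McIntosh and Meyer \cite{CMM}
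proved it for all $M$. Many other proofs followed (see for instance \cite{CJS, MV}).
The order of growth was found by Murai, who gave the upper bound below, and by David, who gave the lower bound.

\begin{theorem}[\cite{Mu, Da}]\label{known}
There is a constant $C>1$ such that $C^{-1}\sqrt M \leq \widetilde N(M) \leq C\sqrt M$ for all $M \geq 1$.
\end{theorem}

Exact norms are known for certain special contours (see the survey \cite{Kr}). More recent work includes lower
bounds for individual curves by Barrett and Edholm \cite{BE} and uniform bounds for Calder\'on commutators by
Hern\'andez, Mateu and Prat \cite{HMP}. To our knowledge, however, the best constants $N(M)$ and $\widetilde N(M)$
have not been found for any $M>0$, nor has $\widetilde N(M)/\sqrt M$ been shown to converge. In this paper, we compute them for every $M$.

\subsection{Determination of the best constant}
For $0<q<1$, we define
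\begin{equation}\label{Theta}
\Theta(q)=\max_{q \leq m \leq 1} I(q,m), \qquad
I(q,m)=\int_{\arcsin (q/m)}^{\pi/2} \sqrt{\frac{1-m^2}{1-m^2\sin^2 \varphi}}\; d\varphi.
\end{equation}
This is a decreasing homeomorphism of $(0,1)$ onto $(0,\pi/2)$. Throughout the paper, we write $\theta_0=\arctan M$.

\begin{theorem}[see Theorems \ref{upper} and \ref{lower}]\label{main}
For $M>0$, let $q \in (0,1)$ be the solution of $\Theta(q)=\theta_0$. Then
$$
N(M)=\frac{1+\sqrt{1-q^2}}{q}, \qquad \widetilde N(M)=\frac{N(M)}{\sqrt{1+M^2}}.
$$
\end{theorem}

The elliptic integral arises from the differential operator
\begin{equation}\label{operator}
\mathcal N \chi=\chi''+(1+\chi'^2)\tan \chi,
\end{equation}
which acts on functions $\chi(\theta)$ of the tangent angle. The upper bound in Theorem \ref{main} is derived from
the following weighted inequality. Its proof does not assume that the Cauchy integral is bounded.

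\begin{theorem}[see Theorem \ref{weighted}]\label{introweighted}
Let $\chi:[-\theta_0,\theta_0] \to (0,\pi/2)$ be a smooth function with $\mathcal N\chi<0$, and let $k=\tan(\chi/2)$.
If $\Vert A' \Vert_\infty \leq M$, then
$$
\big\Vert k(\theta_A)^{1/2}\, S_\Gamma\, k(\theta_A)^{1/2} \big\Vert \leq 1.
$$
\end{theorem}

We argue by contradiction among periodic graphs whose Riemann maps are polynomials of a given degree.
An infinitesimal step of the Hele-Shaw flow keeps the degree and lowers the maximal slope. On the other hand,
an exact formula (Proposition \ref{variation}) shows that this step raises the weighted norm whenever
that norm equals $1$. Hence no counterexample can have least slope. For the lower bound, we show that the opposite
inequality $\mathcal N\chi>0$ allows any valid weight to be enlarged.

The two properties of the Hele-Shaw flow used here are known (see \cite{GV, GPV}). The use of Green's formula
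with a completed square is familiar from the Bellman function method \cite{NTV}. Our lower bound is a form of
iterated lamination as in the theory of composites \cite{Mi}, and David's examples \cite{Da} are also built by iteration.

\subsection{Applications to the growth of the norm}
The first consequence of Theorem \ref{main} supplies the sharp coefficient in Theorem \ref{known}, together with the behavior for small slopes.

\begin{corollary}\label{asymptotics}
As $M \to \infty$, we have
$$
N(M) \sim \sqrt{\frac{27\pi}{8}}\,M^{3/2}, \qquad \widetilde N(M) \sim \sqrt{\frac{27\pi M}{8}}.
$$
As $M \to 0$, both are equal to $1+\kappa M+O(M^2)$, where $\kappa=\min_{t>0} t^{-1}\cosh t=1.5088\ldots$.
\end{corollary}

The second consequence gives the meaning of the number $q$.

\begin{corollary}\label{projection}
Over all graphs with $\Vert A' \Vert_\infty \leq M$, the supremum of the norm of the Cauchy projection
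$P_\Gamma=(1+S_\Gamma)/2$ is $1/q$, and that of the Kerzman--Stein operator $P_\Gamma-P_\Gamma^*$ is $\sqrt{1-q^2}/q$.
\end{corollary}

\subsection{Plan of this paper}
Section 2 introduces a quadratic form for the Cauchy integral and solves the equation $\mathcal N\chi=0$.
Section 3 contains the variational formula and the proof of Theorem \ref{introweighted}.
In Section 4, we prove both bounds in Theorem \ref{main} and then the corollaries.
The appendix shows that $N(M)$ is also the best constant for strongly starlike closed curves.

\section{Preliminaries on the Cauchy form and the differential equation}

For $X,Y \in \mathbb C^2$, we set
$$
\langle X,Y \rangle=X_1\overline{Y_1}+X_2\overline{Y_2}, \qquad [X,Y]=X_1Y_2-X_2Y_1, \qquad
jX=(-\overline{X_2},\overline{X_1}).
$$
The map $j$ is an antilinear isometry with $j^2=-1$, and
\begin{equation}\label{algebra}
[X,jY]=\langle X,Y \rangle, \qquad \langle X,jY \rangle=[Y,X], \qquad [jX,jY]=\overline{[X,Y]}.
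\end{equation}
In particular, $X$ and $jX$ are orthogonal.

By a {\it test function} we mean a compactly supported Lipschitz map $\sigma=(f,g):\mathbb R \to \mathbb C^2$. We define
$$
B_A(\sigma)=\frac{1}{\pi i}\iint_{\mathbb R^2} \frac{[\sigma(y),\sigma(x)]}{\zeta(y)-\zeta(x)}\,dxdy
=2\int_{\mathbb R} g\,C_Af\,dx.
$$
The integrand of the double integral has compact support and is bounded independently of $A$, because $|\zeta(y)-\zeta(x)| \geq |y-x|$.
Therefore
\begin{equation}\label{continuity}
B_{A_n}(\sigma) \to B_A(\sigma) \quad \text{if $A_n \to A$ locally uniformly.}
\end{equation}
Since $S_\Gamma f=C_A(\zeta' f)$ and $|\zeta'|=1/\cos\theta_A$, the following holds for any function $k$ on $\mathbb R$ that lies between two positive constants.
The bound $\Vert k^{1/2}S_\Gamma k^{1/2} \Vert \leq 1$ is equivalent to
\begin{equation}\label{form}
\Re B_A(\sigma) \leq \int_{\mathbb R} \frac{\cos\theta_A}{k}\,|\sigma|^2\,dx \quad \text{for all test functions $\sigma$}.
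\end{equation}

\begin{proposition}\label{zigzag}
We have $\widetilde N(M)=N(M)\cos\theta_0$.
\end{proposition}

\begin{proof}
The norm of $S_\Gamma$ is that of $|\zeta'|^{1/2}C_A|\zeta'|^{1/2}$ on $L^2(\mathbb R)$. Hence
$\Vert S_\Gamma \Vert \leq \Vert C_A \Vert/\cos\theta_0$, with equality if $|A'|=M$ almost everywhere.
Every $A$ with $\Vert A' \Vert_\infty \leq M$ is a uniform limit of piecewise affine functions with slopes $\pm M$.
By \eqref{continuity}, the supremum of $\Vert C_A \Vert$ over these functions is $\widetilde N(M)$.
\end{proof}

We turn to the operator \eqref{operator}. Substituting $k=\tan(\chi/2)$, we find
\begin{equation}\label{Nk}
\frac{1+k^2}{2}\,\mathcal N\chi=k''+k+\frac{2k(k^2+k'^2)}{1-k^2}.
\end{equation}

\begin{proposition}\label{ode}
The function $\Theta$ is a decreasing homeomorphism of $(0,1)$ onto $(0,\pi/2)$.
For $0<m<1$, there is an even solution $\chi_m$ of $\mathcal N\chi=0$, depending continuously on $m$,
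which decreases from $\arcsin m$ to $0$ on $[0,I(0,m)]$ and satisfies
$$
\chi_m(I(q,m))=\arcsin q \qquad (0 \leq q \leq m).
$$
Moreover, for $\mu>0$, the function $\chi(\theta)=\chi_m(\mu\theta)$ satisfies $\mathcal N\chi=(1-\mu^2)\tan\chi$.
\end{proposition}

\begin{proof}
The integrand in \eqref{Theta} is at most $1$, so $I$ is continuous for $0<q \leq m \leq 1$, and so is $\Theta$.
The maximum in \eqref{Theta} is attained at some $m \in (q,1)$, where $I$ is strictly decreasing in $q$. Thus $\Theta$ is strictly decreasing.
Its limits at the endpoints follow from $I(q,\sqrt q) \leq \Theta(q) \leq \arccos q$.

Let $m'=\sqrt{1-m^2}$. We solve $\varphi'=-\sqrt{1-m^2\sin^2\varphi}/m'$ with $\varphi(0)=\pi/2$, and put
$\chi_m=\arcsin(m\sin\varphi)$. Then
\begin{equation}\label{firstintegral}
\chi_m'=-\frac{m\cos\varphi}{m'}, \qquad 1+\chi_m'^2=\frac{\cos^2\chi_m}{m'^2}, \qquad
\chi_m''=-\frac{\sin\chi_m\cos\chi_m}{m'^2}.
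\end{equation}
The remaining assertions follow from these equations.
\end{proof}

\section{The Hele-Shaw variation for periodic graphs}

In this section, we fix a smooth function $\chi:[-\theta_0,\theta_0] \to (0,\pi/2)$ and put $k=\tan(\chi/2)$, so that $0<k<1$.
Points of the upper half-plane $\mathbb U$ are written as $z=x+is$. Unless a domain is indicated,
integrals in $x$ and $y$ are taken over one period of length $2\pi$.

For $n \geq 1$, let $\mathcal W_n$ be the set of all maps
$$
w(z)=z+\sum_{l=0}^n c_l e^{ilz} \quad \text{with} \quad \Re w'>0 \ \text{on}\ \overline{\mathbb U}.
$$
Such a map is injective on $\overline{\mathbb U}$, satisfies $w(z+2\pi)=w(z)+2\pi$, and sends $\mathbb R$ onto a periodic graph. We write
$$
\log w'=r+i\theta, \qquad \vartheta(w)=\max_{\mathbb R}|\theta|<\pi/2.
$$
The harmonic function $\theta$ tends to $0$ as $s \to \infty$, and $|\theta| \leq \vartheta(w)$ on $\overline{\mathbb U}$.

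First we describe the direction in which $w$ will be moved. Let $p$ be a bounded periodic holomorphic function on $\mathbb U$
with $\Re p=|w'|^{-2}$ on $\mathbb R$. It extends holomorphically across $\mathbb R$. We set
$$
v=-ip, \qquad w_t=w+t\,vw'.
$$
The domain $w(\mathbb U)$ then expands with normal velocity $1/|w'|$, which is the Hele-Shaw law.
A dot denotes the derivative in $t$ at $t=0$. The next lemma is known in substance \cite{GV, GPV}, and we include its short proof.

\begin{lemma}\label{heleshaw}
If $w \in \mathcal W_n$, then $w_t \in \mathcal W_n$ for small $|t|$, and
\begin{equation}\label{thetadot}
\dot\theta=(\Re v)\,\theta_x+e^{-2r}\theta_s \quad \text{on } \mathbb R.
\end{equation}
If $\vartheta(w)>0$, then $\vartheta(w_t)<\vartheta(w)$ for all small $t>0$.
\end{lemma}

\begin{proof}
Write $F^*(z)=\overline{F(\bar z)}$. On $\mathbb R$, we have $pw'=2/(w')^*-p^*w'$.
The left side is bounded and holomorphic in $\mathbb U$. The right side is holomorphic in the lower half-plane and is $O(|e^{inz}|)$ there.
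Hence $pw'$ is a polynomial in $e^{iz}$ of degree at most $n$, which proves the first assertion.

On $\mathbb R$, we have $\Im v=-e^{-2r}$, and so
$$
\dot\theta=\Im\big(v(r_x+i\theta_x)+v_x\big)=(\Re v)\,\theta_x+e^{-2r}r_x.
$$
This is \eqref{thetadot}, since $r_x=\theta_s$. If $\vartheta(w)>0$, then $\theta$ is not constant.
At a point of $\mathbb R$ where $\theta=\pm\vartheta(w)$, we have $\theta_x=0$, and $\pm\theta_s<0$ by the Hopf lemma.
Thus $\pm\dot\theta<0$ at every such point, and the last assertion follows by compactness.
\end{proof}

We let the Cauchy integral act on {\it antiperiodic} functions, that is, those with $f(x+2\pi)=-f(x)$:
$$
S_wf(x)={\rm p.v.}\!\int K_w(x,y)f(y)\,dy, \qquad
K_w(x,y)=\frac{\sqrt{w'(x)}\sqrt{w'(y)}}{2\pi i\,\sin\frac{w(y)-w(x)}{2}}.
$$
The kernel is antisymmetric. For $w(z)=z$, the operator multiplies $e^{i\xi x}$ by ${\rm sgn}\,\xi$ for $\xi \in \mathbb Z+\frac12$.
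In general, $S_w$ differs from this multiplier by an operator whose kernel is smooth and depends smoothly on $w \in \mathcal W_n$.

Suppose that $\vartheta(w) \leq \theta_0$. Then $\chi(\theta)$ and $k(\theta)$ are functions on $\overline{\mathbb U}$, which we again denote by $\chi$ and $k$.
For an antiperiodic $\mathbb C^2$-valued function $\sigma$, we define
$$
B_w(\sigma)=\int [S_w\sigma,\sigma]\,dx, \qquad E_w(\sigma)=\Re B_w(\sigma)-\int \frac{|\sigma|^2}{k}\,dx.
$$
We also put $\lambda(w)=\Vert k^{1/2}S_wk^{1/2} \Vert$. As in \eqref{form}, we have $\lambda(w) \leq 1$ if and only if $E_w \leq 0$.

The following formula is the main step of the paper. We write $\partial=(\partial_x-i\partial_s)/2$ and $\Pi=[0,2\pi] \times [0,\infty)$.

\begin{proposition}\label{variation}
Let $w \in \mathcal W_n$ with $0<\vartheta(w) \leq \theta_0$, and let $\sigma$ be a smooth antiperiodic function satisfying
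$\sigma=k\,jS_w\sigma$. Define the holomorphic function
$$
\Phi(z)=\int K_w(z,y)\sigma(y)\,dy \qquad (z \in \mathbb U),
$$
and put $a_1=\tan\chi\,\partial\chi+\partial r$ and $a_2=\partial\chi-\tan\chi\,\partial r$. Then the right derivative $\dot E$ of
$E_{w_t}(\sigma)$ at $t=0$ is
$$
\dot E=\iint_\Pi e^{-2r}\Big( \sin 2\chi\,\big|\Phi'-a_1\Phi-a_2\,j\Phi\big|^2
-\frac12\,(\mathcal N\chi)(\theta)\,|\nabla\theta|^2|\Phi|^2 \Big)\,dxds.
$$
\end{proposition}

\begin{proof}
Put $\Psi=S_w\sigma$, so that $\sigma=k\,j\Psi$. We first express $\dot E$ as a boundary integral of $\Psi$.

Let $L=v\,\frac{d}{dx}+\frac12 v'$. Since $\dot w=vw'$, we have $\dot K_w=(L_x+L_y)K_w$ off the diagonal.
The function $K_w(x,y)[\sigma(y),\sigma(x)]$ is smooth and periodic in both variables, and its integral is $B_w(\sigma)$.
Integration by parts and the antisymmetry of $K_w$ give
\begin{align*}
\dot B&=-\iint K_w(x,y)\big([L\sigma(y),\sigma(x)]+[\sigma(y),L\sigma(x)]\big)\,dxdy\\
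&=-2\int[\Psi,L\sigma]\,dx=\int v\,\big([\Psi_x,\sigma]-[\Psi,\sigma_x]\big)\,dx.
\end{align*}
By \eqref{algebra}, we have $[\Psi_x,\sigma]=k\langle\Psi_x,\Psi\rangle$ and
$[\Psi,\sigma_x]=k_x|\Psi|^2+k\langle\Psi,\Psi_x\rangle$. Hence
$$
\Re\dot B=\int \big(2ke^{-2r}\Im\langle\Psi_x,\Psi\rangle-(\Re v)\,k_x|\Psi|^2\big)\,dx.
$$
The second term of $E_{w_t}(\sigma)$ contributes $\int \dot k\,|\Psi|^2dx$, and $\dot k=(\Re v)k_x+e^{-2r}k_s$ by \eqref{thetadot}. Therefore
\begin{equation}\label{boundary1}
\dot E=\int e^{-2r}\big(2k\Im\langle\Psi_x,\Psi\rangle+k_s|\Psi|^2\big)\,dx.
\end{equation}

Next we pass from $\Psi$ to $\Phi$. The function $\Phi$ is antiperiodic and smooth on $\overline{\mathbb U}$, and
both $\Phi$ and $\Phi'$ are $O(e^{-s/2})$. The Plemelj formula gives
\begin{equation}\label{plemelj}
\Phi=\Psi+\sigma=\Psi+k\,j\Psi \quad \text{on } \mathbb R.
\end{equation}
With $c=\cos(\chi/2)$ and $d=\sin(\chi/2)$, this means that $\Psi=c\,(c\Phi-d\,j\Phi)$. Let
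$$
Q=\langle\Phi',j\Phi\rangle=[\Phi,\Phi'].
$$
The last expression shows that $Q$ is holomorphic. By \eqref{algebra}, we have $\langle j\Phi',\Phi\rangle=-\overline Q$ and
$\langle j\Phi',j\Phi\rangle=\langle\Phi,\Phi'\rangle$. Since $\Phi$ and $j\Phi$ are orthogonal,
the derivatives of $c$ and $d$ contribute only real terms to $\langle\Psi_x,\Psi\rangle$. Thus
$$
|\Psi|^2=c^2|\Phi|^2, \qquad
\Im\langle\Psi_x,\Psi\rangle=c^2\big(\cos\chi\,\Im\langle\Phi',\Phi\rangle-\sin\chi\,\Im Q\big).
$$
Moreover, $\partial_s|\Phi|^2=-2\Im\langle\Phi',\Phi\rangle$, $2kc^2=\sin\chi$, and $k_sc^2=\chi_s/2$. Setting
$$
\rho=e^{-2r}\sin\chi\cos\chi, \qquad h=e^{-2r}\sin^2\chi,
$$
we can rewrite \eqref{boundary1} as
$$
\dot E=-\frac12\int\big(\rho\,\partial_s|\Phi|^2-e^{-2r}\chi_s|\Phi|^2\big)\,dx-\Im\int hQ\,dx.
$$

We now apply Green's formula on $\Pi$. The lateral sides cancel by periodicity, and there is no contribution from infinity. This gives
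\begin{equation}\label{green}
\dot E=\iint_\Pi\Big(\frac12\,{\rm div}\big(\rho\nabla|\Phi|^2-e^{-2r}|\Phi|^2\nabla\chi\big)-2\Re(Q\,\bar\partial h)\Big)\,dxds.
\end{equation}
Direct differentiation yields
$$
\nabla\rho-e^{-2r}\nabla\chi=-2\rho\,(\tan\chi\,\nabla\chi+\nabla r), \qquad \bar\partial h=2\rho\,\overline{a_2}.
$$
We also have $\Delta|\Phi|^2=4|\Phi'|^2$, and $\nabla u\cdot\nabla|\Phi|^2=4\Re(\bar\partial u\,\langle\Phi',\Phi\rangle)$ for any real function $u$.
Hence the integrand in \eqref{green} equals
\begin{align*}
&2\rho|\Phi'|^2-4\rho\Re\big(\overline{a_1}\langle\Phi',\Phi\rangle+\overline{a_2}\langle\Phi',j\Phi\rangle\big)
-\tfrac12|\Phi|^2\,{\rm div}(e^{-2r}\nabla\chi)\\
&\quad=2\rho\,|\Phi'-a_1\Phi-a_2\,j\Phi|^2
-|\Phi|^2\Big(2\rho\,(|a_1|^2+|a_2|^2)+\tfrac12\,{\rm div}(e^{-2r}\nabla\chi)\Big).
\end{align*}
Finally, $r$ and $\theta$ are conjugate harmonic functions, so $|\nabla r|=|\nabla\theta|$ and $\nabla r\cdot\nabla\theta=0$. It follows that
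$$
|a_1|^2+|a_2|^2=\frac{(1+\chi'^2)|\nabla\theta|^2}{4\cos^2\chi}, \qquad
{\rm div}(e^{-2r}\nabla\chi)=e^{-2r}\chi''|\nabla\theta|^2,
$$
where the primes on $\chi$ refer to the variable $\theta$. The coefficient of $-|\Phi|^2$ is therefore
$\frac12e^{-2r}(\mathcal N\chi)|\nabla\theta|^2$, as required.
\end{proof}

\begin{proposition}\label{polynomial}
If $\mathcal N\chi<0$, then $\lambda(w)<1$ for every $w \in \mathcal W_n$ with $\vartheta(w) \leq \theta_0$.
\end{proposition}

\begin{proof}
Neither $\lambda$ nor $\vartheta$ depends on the coefficient $c_0$. We claim that
$$
\mathcal K=\{w \in \mathcal W_n : c_0=0,\ \vartheta(w) \leq \theta_0\}
$$
is compact. Since $\Re w'$ is positive with mean $1$ on $\mathbb R$, we have $|lc_l| \leq 2$.
For a limit $w$ of elements of $\mathcal K$, the entire function $w'$ maps $\overline{\mathbb U}$ into the closed sector of
opening $2\theta_0<\pi$ about the positive axis, and $w' \not\equiv 0$.
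If $w'$ had a zero in $\overline{\mathbb U}$, then its values on a small half-disk about that zero would not lie in this sector.
Thus $w \in \mathcal K$, and the claim follows.

The functions $\lambda$ and $\vartheta$ are continuous on $\mathcal K$. Suppose that $\lambda \geq 1$ somewhere on $\mathcal K$, and
among all such points choose $w$ with the least value of $\vartheta$. We have $\vartheta(w)>0$, for otherwise $w(z)=z$ and
$\lambda(w)=k(0)<1$. By Lemma \ref{heleshaw} and minimality,
\begin{equation}\label{below}
\lambda(w_t)<1 \quad \text{for all small } t>0.
\end{equation}
In particular, $\lambda(w)=1$.

The operator $T=k^{1/2}S_wk^{1/2}$ is a pseudodifferential operator of order zero, and $T^*T$ has principal symbol $k^2<1$.
Hence $1=\Vert T \Vert^2$ lies outside the essential spectrum of $T^*T$ and is an eigenvalue. A corresponding eigenfunction $f$ is smooth,
because $T^*T-1$ is elliptic. The smooth function $\sigma=k^{1/2}(f,\overline{Tf}) \not\equiv 0$ satisfies $E_w(\sigma)=0$.
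Since $E_w \leq 0$, its first variation at $\sigma$ vanishes:
$$
\Re\int\Big([S_w\sigma,\eta]-\frac{\langle\eta,\sigma\rangle}{k}\Big)\,dx=0 \quad \text{for all antiperiodic } \eta.
$$
By \eqref{algebra}, this means that $\sigma=k\,jS_w\sigma$.

Now Proposition \ref{variation} applies. We have $\Phi \not\equiv 0$ by \eqref{plemelj}, and $\theta$ is not constant. Hence $\dot E>0$.
Then $E_{w_t}(\sigma)>0$ for small $t>0$, which contradicts \eqref{below}.
\end{proof}

It remains to remove the polynomial and periodic assumptions.

\begin{lemma}\label{periodic}
Suppose that $\mathcal N\chi<0$. If $A$ is $2\pi$-periodic with $\Vert A' \Vert_\infty \leq M$, then every Lipschitz antiperiodic function $\sigma$ satisfies
\begin{equation}\label{periodicform}
\Re\iint\frac{[\sigma(y),\sigma(x)]}{2\pi i\,\sin\frac{\zeta(y)-\zeta(x)}{2}}\,dxdy
\leq\int\frac{\cos\theta_A}{k(\theta_A)}\,|\sigma|^2\,dx.
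\end{equation}
\end{lemma}

\begin{proof}
By mollification and dominated convergence, we may assume that $A$ is smooth. The image under $e^{i\zeta}$ of the domain above the graph,
with the origin added, is a smooth Jordan domain. Let $W$ be a conformal map of the unit disk onto it with $W(0)=0$, and define
$w$ by $e^{iw(z)}=W(e^{iz})$. By the Kellogg--Warschawski theorem \cite[Theorems 3.5 and 3.6]{Po}, $w$ is smooth on
$\overline{\mathbb U}$ with $w' \neq 0$. Moreover, $w' \to 1$ as $s \to \infty$, and $\arg w'$ is the tangent angle of the graph on $\mathbb R$.

The Fej\'er means of $w'$ converge uniformly and take their values in the convex hull of $w'(\mathbb R)$.
They are therefore the derivatives of maps $w_n \in \mathcal W_n$ with $\vartheta(w_n) \leq \theta_0$.
Proposition \ref{polynomial} gives $E_{w_n} \leq 0$. Writing $B_{w_n}$ as a double integral, we see by dominated convergence that
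$E_w \leq 0$ on Lipschitz antiperiodic functions. We apply this to $(\sigma\circ\Re w)\,\Re w'/\sqrt{w'}$ and take $\Re w$ as the new variable.
The result is \eqref{periodicform}.
\end{proof}

\begin{theorem}\label{weighted}
Suppose that $\mathcal N\chi<0$. If $\Vert A' \Vert_\infty \leq M$, then \eqref{form} holds with $k=k(\theta_A)$.
\end{theorem}

\begin{proof}
Fix a test function $\sigma$. We change $A$ outside an interval containing the support of $\sigma$ and then mollify.
By \eqref{continuity} and dominated convergence, this allows us to assume that $A$ is smooth with compact support.
For small $\delta>0$, the functions $\delta A(x/\delta)$ and $\sigma(x/\delta)$ are supported in $(-1,1)$.
We extend the first periodically and the second antiperiodically. Then \eqref{periodicform} becomes
$$
\Re\iint_{\mathbb R^2}\frac{\delta\,[\sigma(y),\sigma(x)]}{2\pi i\,\sin\frac{\delta(\zeta(y)-\zeta(x))}{2}}\,dxdy
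\leq\int_{\mathbb R}\frac{\cos\theta_A}{k(\theta_A)}\,|\sigma|^2\,dx.
$$
Letting $\delta \to 0$, we obtain \eqref{form}.
\end{proof}

\section{The best constant for Lipschitz graphs}

Let $q$ be the solution of $\Theta(q)=\theta_0$, and put $\chi_*=\arcsin q$. Then $\cot(\chi_*/2)=(1+\sqrt{1-q^2})/q$.
In view of Proposition \ref{zigzag}, Theorem \ref{main} is the statement that $N(M)=\cot(\chi_*/2)$. We begin with the upper bound.

\begin{theorem}\label{upper}
We have $N(M) \leq \cot(\chi_*/2)$.
\end{theorem}

\begin{proof}
Choose $m \in (q,1)$ with $I(q,m)=\theta_0$. By Proposition \ref{ode}, if $\mu>1$ is close to $1$, then
$\chi(\theta)=\chi_m(\mu\theta)$ maps $[-\theta_0,\theta_0]$ into $(0,\pi/2)$ and satisfies $\mathcal N\chi<0$.
Its minimum is $\chi_m(\mu\theta_0)$. Theorem \ref{weighted} gives $N(M) \leq \cot(\chi_m(\mu\theta_0)/2)$, and we let $\mu \to 1$.
\end{proof}

For the lower bound, we consider all weights for which the inequality holds. We call a subset $\mathcal A$ of
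$[-\theta_0,\theta_0] \times (0,\infty)$ {\it admissible} if \eqref{form} holds whenever
$(\theta_A,k):\mathbb R \to \mathcal A$ is a step function with finitely many jumps.
The rectangle $[-\theta_0,\theta_0] \times (0,1/N(M)]$ is admissible. A set is admissible if all its finite subsets are,
so by Zorn's lemma the rectangle is contained in a maximal admissible set. We fix such a set $\mathcal A$. It has the following properties.
\begin{itemize}
\item[(a)] If $(\theta,k) \in \mathcal A$ and $0<\tilde k<k$, then $(\theta,\tilde k) \in \mathcal A$.
\item[(b)] The set $\mathcal A$ is closed in $[-\theta_0,\theta_0] \times (0,\infty)$. Moreover, \eqref{form} holds whenever
$(\theta_A,k)$ is piecewise continuous with values in a compact subset of $\mathcal A$.
\item[(c)] Every $(\theta,k) \in \mathcal A$ satisfies $k \leq 1$.
\end{itemize}
Indeed, (a) follows from maximality, and (b) from maximality and \eqref{continuity} by uniform approximation of $(\theta_A,k)$.
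Property (c) holds because $\Vert S_\Gamma \Vert=1$ for a straight line.

The next lemma is the counterpart of Proposition \ref{variation}.

\begin{lemma}\label{insertion}
Let $k$ be a smooth function on an open interval $J \subset (-\theta_0,\theta_0)$ whose graph lies in $\mathcal A$.
Suppose either that $k=\tan(\chi/2)<1$ with $\mathcal N\chi>0$ on $J$, or that $k \equiv 1$.
Then, for every compact set $J_0 \subset J$, there is $\delta>0$ such that the graph of $k+\delta$ over $J_0$ lies in $\mathcal A$.
\end{lemma}

\begin{proof}
We regard $\tau=\cos\theta/k(\theta)$ as a function of the slope $a=\tan\theta$. Fix $\theta \in J$, and let $b=1+ia$.
For $\alpha,\beta \in \mathbb C$ and small $\varepsilon>0$, we put
$$
P(t)=1+\varepsilon\alpha\cos t, \qquad R(t)=\varepsilon\beta\sin t, \qquad
Z(t,u)=P(t+u)R(t)-R(t+u)P(t).
$$
With $d(t,u)=\sin(t+u)-\sin t$, we have
\begin{equation}\label{Z}
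Z=-\varepsilon\beta\,d-\varepsilon^2\alpha\beta\sin u.
\end{equation}
We also define
\begin{align*}
D(t,u)&=\frac{1}{bu+i\varepsilon d(t,u)}-\frac{1}{bu},\\
e&=\frac{i\varepsilon^2\alpha\beta}{b}+\frac{1}{2\pi}\int_0^{2\pi}\frac{1}{\pi i}\int_{\mathbb R}DZ\,du\,dt,\\
\tau_\varepsilon&=\frac{1}{2\pi}\int_0^{2\pi}\tau(a+\varepsilon\cos t)\big(|P|^2+|R|^2\big)\,dt-\Re e.
\end{align*}
Here $|DZ| \leq C\varepsilon^2\min\{1,u^{-2}\}$, and $\tau_\varepsilon>0$ for small $\varepsilon$.

We first prove that the point $(\theta,\cos\theta/\tau_\varepsilon)$ belongs to $\mathcal A$. By maximality, it suffices to verify \eqref{form}
for a step function $(\theta_A,\tilde k)$ that takes this value on a finite union $V$ of open intervals and has values in $\mathcal A$
on its other intervals. Since $C_A$ is bounded by Theorem \ref{upper}, we may assume that $\sigma$ is smooth and vanishes near the jumps.

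Choose a finite union $V_0 \subset V$ of disjoint compact intervals, with endpoints in $2\pi\mathbb Q$, whose interior contains
$V \cap {\rm supp}\,\sigma$. We let $n \to \infty$ through integers for which $\sin nx$ vanishes at these endpoints. On $V_0$, we set
$$
A_n=A+\frac{\varepsilon}{n}\sin nx, \qquad P_n=P(nx), \qquad R_n=R(nx).
$$
Outside $V_0$, we set $A_n=A$, $P_n=1$ and $R_n=0$. Then $\sigma_n=P_n\sigma+R_n\,j\sigma$ is a test function with
$|\sigma_n|^2=(|P_n|^2+|R_n|^2)|\sigma|^2$. We use the weight $k(\theta_{A_n})$ on $V$ and the weight $\tilde k$ elsewhere. By (b),
\begin{equation}\label{nth}
\Re B_{A_n}(\sigma_n) \leq \int_{\mathbb R \setminus V}\frac{\cos\theta_A}{\tilde k}|\sigma|^2dx
+\int_{V_0}\tau(a+\varepsilon\cos nx)\,|\sigma_n|^2dx.
\end{equation}

We compute the limit of the left side. By \eqref{algebra}, the numerator $[\sigma_n(y),\sigma_n(x)]$ is the sum of
\begin{align*}
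&P_n(y)P_n(x)\,[\sigma(y),\sigma(x)]+R_n(y)R_n(x)\,\overline{[\sigma(y),\sigma(x)]}\\
&\qquad+i\big(P_n(y)R_n(x)+R_n(y)P_n(x)\big)\Im\langle\sigma(y),\sigma(x)\rangle
\end{align*}
and
\begin{equation}\label{singular}
\big(P_n(y)R_n(x)-R_n(y)P_n(x)\big)\Re\langle\sigma(y),\sigma(x)\rangle.
\end{equation}
In the first expression, the factors involving $\sigma$ are $O(|x-y|)$. After division by $\zeta_n(y)-\zeta_n(x)$, where $\zeta_n=x+iA_n$,
they converge in $L^1(\mathbb R^2)$. Since $P_n \to 1$ and $R_n \to 0$ in the weak-$*$ sense, this expression contributes $B_A(\sigma)$ in the limit.

For the same reason, the pairs $(x,y)$ that do not lie in a common component of $V_0$ contribute $o(1)$ in \eqref{singular}.
Indeed, on these pairs \eqref{singular} vanishes in a fixed neighborhood of the diagonal.
On a component $V_1$ of $V_0$, we put $t=nx$ and $u=n(y-x)$. The first factor of \eqref{singular} is $Z(t,u)$, and
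$$
\frac{1}{\zeta_n(y)-\zeta_n(x)}=\frac{1}{b(y-x)}+nD(t,u).
$$
By the integrable bound for $DZ$, the term $nD$ contributes in the limit the double integral in the definition of $e$, multiplied by $\int_{V_1}|\sigma|^2$.
For the term $1/(b(y-x))$, we use \eqref{Z}. The part containing $\sin ny-\sin nx$ tends to $0$ by the Riemann--Lebesgue lemma, because
${\rm p.v.}\int_{V_1}\Re\langle\sigma(y),\sigma(x)\rangle\,dy/(y-x)$ is bounded.
The part containing $\sin n(y-x)$ is a Dirichlet integral, and it tends to $(i\varepsilon^2\alpha\beta/b)\int_{V_1}|\sigma|^2$. Altogether,
$$
B_{A_n}(\sigma_n) \to B_A(\sigma)+e\int_V|\sigma|^2dx.
$$
Passing to the limit in \eqref{nth}, we obtain \eqref{form} with $\cos\theta_A/\tilde k=\tau_\varepsilon$ on $V$.
Hence $(\theta,\cos\theta/\tau_\varepsilon) \in \mathcal A$.

Next we expand $\tau_\varepsilon$. We have
$$
DZ=\frac{i\varepsilon^2\beta\,d^2}{b^2u^2}+O\big(\varepsilon^3\min\{1,u^{-2}\}\big).
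$$
The mean of $d^2$ in $t$ is $1-\cos u$, and $\int_{\mathbb R}(1-\cos u)u^{-2}du=\pi$. With $\gamma=i/b$, it follows that
$e=\varepsilon^2\beta\gamma(\alpha-\gamma)+O(\varepsilon^3)$. Therefore $\tau_\varepsilon=\tau-G\varepsilon^2+O(\varepsilon^3)$, where
$$
G=\Re\big(\beta\gamma(\alpha-\gamma)\big)-\frac{\tau_{aa}}{4}-\tau_a\Re\alpha-\frac{\tau}{2}\big(|\alpha|^2+|\beta|^2\big).
$$
We choose $\beta=\overline{\gamma(\alpha-\gamma)}/\tau$ and write $\alpha=\eta-\tau_a/\tau$. Since $d/da=\cos^2\theta\,d/d\theta$, we have
$$
\frac{|\gamma|}{\tau}=k, \qquad
\frac{\tau_a^2}{2\tau^2}-\frac{\tau_{aa}}{4\tau}=\frac{\cos^4\theta\,(k''+k)}{4k}, \qquad
\nu:=\frac{\tau_a}{\tau}+\gamma=\cos^2\theta\,\Big(i-\frac{k'}{k}\Big).
$$
These identities give
$$
\frac{G}{\tau}=\frac{\cos^4\theta\,(k''+k)}{4k}+\frac{k^2|\eta-\nu|^2-|\eta|^2}{2}.
$$
If $k=1$, this is unbounded above in $\eta$, because $\nu \neq 0$. If $k<1$, its maximum in $\eta$ is
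$$
\cos^4\theta\,\Big(\frac{k''+k}{4k}+\frac{k^2+k'^2}{2(1-k^2)}\Big)=\frac{(1+k^2)\cos^4\theta}{8k}\,\mathcal N\chi>0
$$
by \eqref{Nk}. In both cases, we can choose $\alpha$ and $\beta$ so that $G>0$.

The same $\alpha$ and $\beta$ work for all nearby $\theta$, and the error $O(\varepsilon^3)$ is locally uniform in $\theta$.
For a small fixed $\varepsilon$, the difference $\cos\theta/\tau_\varepsilon-k(\theta)$ thus has a positive lower bound near the given point.
The lemma follows from (a) and the compactness of $J_0$.
\end{proof}

We now push a family of such functions upward until it violates (c).

\begin{theorem}\label{lower}
We have $N(M) \geq \cot(\chi_*/2)$.
\end{theorem}

\begin{proof}
Suppose not. Then there are numbers $\chi_*<\psi_0<\psi_1<\pi/2$ with $\tan(\psi_1/2) \leq 1/N(M)$.
Put $q_0=\sin\psi_0>q$. Since $\Theta(q_0)<\theta_0$, we can choose $\mu \in (0,1)$ and $c_*>0$ with $\Theta(q_0)/\mu+c_*<\theta_0$.
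Fix $c \in (-c_*,c_*)$. For $q_0 \leq m<1$, we define a function on $[-\theta_0,\theta_0]$ by
$$
\psi^m(\theta)=
\begin{cases}
\chi_m(\mu(\theta-c)) & (\mu|\theta-c| \leq I(q_0,m)),\\
\psi_0 & \text{otherwise}.
\end{cases}
$$
It is jointly continuous in $(m,\theta)$. The set $J=\{\psi^m>\psi_0\}$ is an open interval in $(-\theta_0,\theta_0)$, possibly empty.
On $J$, we have $\mathcal N\psi^m=(1-\mu^2)\tan\psi^m>0$ by Proposition \ref{ode}.

Let $\mathcal M$ be the set of all $m \in [q_0,1)$ for which the graph of $\tan(\psi^m/2)$ lies in $\mathcal A$.
It contains $q_0$, and it is closed in $[q_0,1)$ by (b). To see that it is open, take $m \in \mathcal M$.
Lemma \ref{insertion} allows us to raise the graph by a fixed amount over the compact set $\{\psi^m \geq (\psi_0+\psi_1)/2\} \subset J$.
Over the complement of this set, the same is possible because $\mathcal A$ contains $[-\theta_0,\theta_0] \times (0,\tan(\psi_1/2)]$.
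By (a) and continuity in $m$, the set $\mathcal M$ is open. Hence $\mathcal M=[q_0,1)$.

As $m \to 1$, we have $\psi^m(c)=\arcsin m \to \pi/2$. Thus $(c,1) \in \mathcal A$ for every $c \in (-c_*,c_*)$.
Applying Lemma \ref{insertion} with $k \equiv 1$, we find a point of $\mathcal A$ with $k>1$. This contradicts (c).
\end{proof}

Theorem \ref{main} is now proved, and we derive its corollaries.

\begin{proof}[Proof of Corollary \ref{asymptotics}]
First let $M \to \infty$, so that $q \to 0$. We have
$$
\frac\pi2-I(q,m)=\arcsin\frac qm+\int_{\arcsin(q/m)}^{\pi/2}\Big(1-\Big(1+\frac{m^2\cos^2\varphi}{1-m^2}\Big)^{-1/2}\Big)\,d\varphi.
$$
Both terms are non-negative, and the minimum over $m$ tends to $0$. Hence the minimizers satisfy $q/m \to 0$ and $m \to 0$.
Under these two conditions, the right side is $(1+o(1))(q/m+\pi m^2/8)$. The function $q/m+\pi m^2/8$ is least at $m^3=4q/\pi$, where
both conditions hold. Therefore
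$$
\frac1M \sim \frac\pi2-\Theta(q) \sim \frac32\Big(\frac{\pi q^2}{4}\Big)^{1/3}, \qquad
N(M) \sim \frac2q \sim \sqrt{\frac{27\pi}{8}}\,M^{3/2}.
$$

Next let $M \to 0$, so that $\epsilon=\sqrt{1-q^2} \to 0$. We use $u=\cos\chi_m$ as the variable of integration. By \eqref{firstintegral},
$$
I(q,m)=\int_{m'}^{\epsilon}\frac{m'\,du}{\sqrt{1-u^2}\sqrt{u^2-m'^2}}=(1+O(\epsilon^2))\,m'\,{\rm arccosh}\frac{\epsilon}{m'}.
$$
Writing $m'=\epsilon/\cosh t$, we obtain $\theta_0=(1+O(\epsilon^2))\,\epsilon/\kappa$. Thus $N(M)=1+\epsilon+O(\epsilon^2)=1+\kappa M+O(M^2)$.
The assertions on $\widetilde N(M)$ follow from Proposition \ref{zigzag}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{projection}]
The operator $P_\Gamma$ is an idempotent different from $0$ and $1$. With respect to its range and the orthogonal complement, it has the block form
$\left(\begin{smallmatrix}1&X\\0&0\end{smallmatrix}\right)$. Hence
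$$
\Vert P_\Gamma-P_\Gamma^* \Vert=\Vert X \Vert, \qquad \Vert P_\Gamma \Vert=\sqrt{1+\Vert X \Vert^2}, \qquad
\Vert S_\Gamma \Vert=\Vert X \Vert+\sqrt{1+\Vert X \Vert^2}.
$$
By Theorem \ref{main}, the supremum of $\Vert X \Vert$ is $\sqrt{1-q^2}/q$.
\end{proof}

\section{Appendix: The Cauchy integral on strongly starlike curves}

Let $A$ be $2\pi$-periodic with $\Vert A' \Vert_\infty \leq M$. The closed curve
$$
\Lambda_A=\{e^{-A(x)}e^{ix} : x \in \mathbb R\}
$$
is {\it strongly starlike}: its normal makes an angle of at most $\theta_0$ with the radius vector.
The Cauchy singular integral $S_{\Lambda_A}$ on $L^2(\Lambda_A)$ is defined by the same formula as $S_\Gamma$.

\begin{theorem}
The supremum of $\Vert S_{\Lambda_A} \Vert$ over all such $A$ is $N(M)$.
\end{theorem}

\begin{proof}
The curve is parametrized by $e^{i\zeta(x)}$. For $f \in L^2(\Lambda_A)$, consider the antiperiodic function
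$F=f(e^{i\zeta})\,e^{i\zeta/2}\zeta'$. Then $\Vert f \Vert^2=\int|F|^2\cos\theta_A\,dx$, and
$$
e^{i\zeta(x)/2}\,(S_{\Lambda_A}f)(e^{i\zeta(x)})={\rm p.v.}\!\int\frac{F(y)\,dy}{2\pi i\,\sin\frac{\zeta(y)-\zeta(x)}{2}}.
$$
Hence, for a constant $k>0$, the bound $\Vert S_{\Lambda_A} \Vert \leq 1/k$ is equivalent to \eqref{periodicform} with this constant weight.
Lemma \ref{periodic}, applied to the functions $\chi$ in the proof of Theorem \ref{upper}, shows that the supremum $N'$ in question is at most $\cot(\chi_*/2)=N(M)$.
Conversely, \eqref{periodicform} holds with $k=1/N'$ for all periodic $A$. The limiting argument in the proof of Theorem \ref{weighted}
then gives \eqref{form} with $k=1/N'$ for all graphs of slope at most $M$. Thus $N(M) \leq N'$.
\end{proof}

\end{document}
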